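\documentclass{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\title{The ball solves the Kakeya problem for $k$-discs when $k\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\leb}{\mathcal{L}}
\newcommand{\rea}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\qua}{\mathbb{H}}
\newcommand{\na}{\mathcal{N}}
\newcommand{\av}{\mathcal{A}}
\newcommand{\el}{\mathcal{E}}
\newcommand{\psh}{\mathcal{P}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arccoth}{arccoth}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\begin{abstract}
We show that for $3\leq k<d$, a subset of $\rea^d$ which contains a translate of every $k$-dimensional unit disc has at least the volume of the unit ball. For $k=2$ this is false in high dimensions, but it remains true up to a factor $(2/\pi)^d$. We also obtain a maximal inequality for $k$-planes with the best constant, and a version in which the ball is replaced by an arbitrary convex body.
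\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be the closed unit ball of $\rea^d$, let $\leb^d$ be Lebesgue measure, and let $G(d,k)$ be the Grassmannian, with its invariant probability measure. We call a measurable set $E\subset\rea^d$ a \emph{$(d,k)$ disc set} if it contains a translate of $B\cap L$ for every $L\in G(d,k)$. The ball itself is an example. Kakeya's problem, in this setting, is to find how much volume can be saved by moving the discs, that is, to determine
\[
\kappa(d,k)=\inf\left\{\frac{\leb^d(E)}{\leb^d(B)} : E \text{ is a } (d,k) \text{ disc set}\right\}.
\]

For segments the ball is far from optimal. P\'al \cite{pal} showed that the best convex set in the plane is a triangle, and Besicovitch's construction \cite{bes} gives $\kappa(d,1)=0$. For $k\geq2$, work has centered on the conjecture that $\kappa(d,k)>0$, which is usually approached through $L^p$ bounds for the operator
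\[
\na^k[f](L)=\sup_{x\in\rea^d}\int_{x+L}f\,d\leb^k .
\]
Sets with a $k$-plane in each direction were shown to have positive measure by Marstrand \cite{mar} for $(d,k)=(3,2)$, by Falconer \cite{fal} for $k>d/2$, and by Bourgain \cite{bg} for $2^{k-1}+k\geq d$. R.~Oberlin simplified and extended Bourgain's argument in \cite{ob1}, and reached $(1+\sqrt2)^{k-1}+k>d$ in \cite{ob2}. A recent manuscript of OpenAI \cite{oai} proves the local smoothing conjecture, and hence the Kakeya maximal conjecture, in all dimensions. By Proposition 3.1 of \cite{ob1} this gives $\kappa(d,k)>0$ for every $k\geq2$; see also \cite{li}.

These arguments lose constants, and as far as we know the value of $\kappa(d,k)$ has not been found for any pair with $2\leq k<d$. Over the field with $q$ elements, Ellenberg, Oberlin and Tao \cite{eot} showed that the analogous density tends to $1$ as $q\to\infty$ whenever $k\geq2$. We prove that in Euclidean space no volume at all can be saved once $k\geq 3$.

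\begin{thm}\label{ball}
If $3\leq k<d$, then every $(d,k)$ disc set $E$ satisfies
\[
\leb^d(E)\geq\leb^d(B).
\]
Thus $\kappa(d,k)=1$. If $k\geq4$, equality holds only when $E$ differs from a unit ball by a null set.
\end{thm}

The restriction on $k$ cannot be relaxed.

\begin{thm}\label{two}
For $d\geq3$,
\begin{equation}\label{twobounds}
\left(\frac2\pi\right)^d\leq\kappa(d,2)\leq\sqrt{2d}\left(\frac e\pi\right)^{d/2}.
\end{equation}
In particular, $\kappa(d,2)<1$ for $d\geq28$.
\end{thm}

The upper bound comes from a regular simplex. The same construction for $k$-discs gives a ratio of order $\sqrt d\,(ke/2\pi)^{d/2}$, and $2\pi/e$ lies between $2$ and $3$.

Behind Theorem \ref{ball} is a maximal inequality with the best constant. Let $\mu_L$ be the probability measure on $B\cap L$ whose density is proportional to $|y|^{d-k}$. By polar coordinates, the average of the measures $\mu_L$ is the uniform distribution on $B$. Put
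\[
\av^k[f](L)=\sup_{x\in\rea^d}\int f(x+y)\,d\mu_L(y).
\]

\begin{thm}\label{maximal}
Suppose $3\leq k<d\leq p$. Then, for every Borel function $f\geq0$,
\begin{equation}\label{maxbound}
\|\av^kf\|_{L^p(G(d,k))}\leq\leb^d(B)^{-1/p}\,\|f\|_{L^p(\rea^d)},
\end{equation}
with equality for $f=\chi_B$.
\end{thm}

Without the supremum, (\ref{maxbound}) is H\"older's inequality. The theorem says that translating each disc separately costs nothing. Note that $\na^kf\lesssim\av^kf$ when $f$ is supported in a ball of radius $\frac14$.

The roundness of $B$ turns out to be inessential. By an \emph{ellipsoid} we mean the image of the sphere $\sph^2$ under an affine map $\rea^3\to\rea^d$. We call it \emph{flat} if the map is not injective, in which case it is a filled ellipse, a segment, or a point.

\begin{thm}\label{convex}
Let $K\subset\rea^d$ be a convex body and let $E\subset\rea^d$ be measurable. If $E$ contains a translate of every ellipsoid in $K$, then
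\begin{equation}\label{convexthree}
\leb^d(E)\geq\leb^d(K).
\end{equation}
If $E$ contains a translate of every flat ellipsoid in $K$, then
\begin{equation}\label{convextwo}
\leb^d(E)\geq(2/\pi)^d\leb^d(K).
\end{equation}
\end{thm}

In particular, however the three-dimensional sections of a convex body are translated, their union has at least the volume of the body. We do not determine $\kappa(d,2)$, and we do not settle the case of equality in Theorem \ref{ball} for $k=3$.

In Section \ref{ellsec} we deduce all four theorems from a sharp bound for a maximal operator over ellipsoids. That bound is proved in Section \ref{masec}. To a function $f$ we attach a quaternionic plurisubharmonic function on the space of $d\times3$ matrices. Its Monge--Amp\`ere mass is controlled by $\int f^d$, while its behavior at infinity, where translations are invisible, records the averages of $f$ over all ellipsoids. We then compare it with an explicit extremal function of $K$.

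The plan of working at infinity goes back to Dvir's polynomial method \cite{dv}. The quaternionic Monge--Amp\`ere operator is due to Alesker \cite{al}. His theory is also cited in X.~Wang's exposition \cite{wa} of \cite{oai}, and we claim no priority for bringing it to Kakeya problems. No result of \cite{oai}, and no other Kakeya estimate, is used below. The sharp constants come from Lemma \ref{leaf} and from the extremal function in Lemma \ref{mass}. In complex pluripotential theory these correspond to the extremal ellipses of Burns, Levenberg and Ma'u \cite{blm} and to the formulas of Lundin \cite{lu} and Baran \cite{ba}.

\section{A maximal operator bound for ellipsoids}\label{ellsec}

Let $V$ be the space of real $d\times3$ matrices with its Euclidean norm $|X|$. We write $d\theta$ and $d\Omega$ for the invariant probability measures on $\sph^2$ and $SO(3)$, and we set $P=\diag(1,1,0)$. For a Borel function $f\geq0$ and $X\in V$, let
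\[
\el[f](X)=\sup_{x\in\rea^d}\int_{\sph^2}f(x+X\theta)\,d\theta .
\]
The strict superlevel sets of such suprema are analytic, so they are measurable for every completed Borel measure. For a convex body $K$, let
\[
N_K(X)=\inf\{r>0: X\sph^2\text{ is contained in a translate of }rK\}.
\]
This is a norm on $V$, and $N_K(X)\leq1$ exactly when a translate of $X\sph^2$ lies in $K$. For $\Omega\in SO(3)$ we have $N_K(X\Omega P)\leq N_K(X\Omega)=N_K(X)$. The norm $N_B$ is the operator norm.

\begin{prop}\label{ellprop}
For every convex body $K\subset\rea^d$ there is a Borel probability measure $S_K$ on $\{N_K=1\}$ such that, for all Borel functions $f\geq0$,
\begin{equation}\label{ellthree}
\int\el[f](X)^d\,dS_K(X)\leq\frac1{\leb^d(K)}\int_{\rea^d}f^d
\end{equation}
and
\begin{equation}\label{elltwo}
\int\left(\frac2\pi\int\el[f](X\Omega P)\,d\Omega\right)^ddS_K(X)\leq\frac1{\leb^d(K)}\int_{\rea^d}f^d.
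\end{equation}
The measure $S_B$ is invariant under left multiplication by $O(d)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{convex}]
Enlarge $E$ to a Borel set of the same measure and take $f=\chi_E$. Under the first hypothesis, $\el[f](X)=1$ whenever $N_K(X)=1$. Under the second, $\el[f](X\Omega P)=1$ for all such $X$ and all $\Omega$. Now apply (\ref{ellthree}) and (\ref{elltwo}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Let $(x,X)$ be a random element of $\rea^d\times V$ such that $X$ has law $S_B$, and let $\theta$ be independent of it and uniform on $\sph^2$. By (\ref{ellthree}) and H\"older's inequality,
\[
\mathbb{E}f(x+X\theta)\leq\leb^d(B)^{-1/d}\|f\|_{L^d}.
\]
Hence $x+X\theta$ has a density whose $L^{d'}$ norm is at most $\leb^d(B)^{-1/d}$. The case of equality in H\"older's inequality now gives the following.
\begin{itemize}
\item[$(*)$] If $x+X\theta$ lies almost surely in a set of measure $\leb^d(B)$, then it is uniformly distributed on that set.
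\end{itemize}
Taking $x=0$, we see that $X\theta$ is uniformly distributed on $B$.

Let $Y\in V$ have $(X^TX)^{1/2}$ as its first three rows and zeros below. Let $g$ be uniform on $O(d)$ and independent of $(Y,\theta)$. By polar decomposition and the invariance of $S_B$, the matrix $gY$ has law $S_B$. The plane $L=g\rea^k$ is uniform on $G(d,k)$, and it contains $gY\theta$ because $k\geq3$. Conditionally on $L$, the law of $gY\theta$ is invariant under the rotations of $L$, and its length $|Y\theta|=|X\theta|$ has density proportional to $r^{d-1}$ on $[0,1]$. So this conditional law is $\mu_L$, and
\[
\av^k[f](L)\leq\mathbb{E}\big(\el[f](gY)\mid L\big).
\]
Jensen's inequality and (\ref{ellthree}) give (\ref{maxbound}) for $p=d$. For larger finite $p$ we use $(\av^kf)^{p/d}\leq\av^k[f^{p/d}]$, and the case $p=\infty$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
An ellipsoid in $B$ stays in $B$ when its center is moved to the origin, and it then lies in some $L\in G(d,k)$. So the inequality follows from (\ref{convexthree}).

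Suppose that $k\geq4$ and $\leb^d(E)=\leb^d(B)$. We may assume that $E$ is Borel. The set of pairs $(L,x)$ with $\mu_L(E-x)=1$ is Borel, so the Jankov--von Neumann theorem \cite[Theorem 18.1]{ke} provides a measurable choice $x=x(L)$. Put $z(g)=x(g\rea^k)$, and let $g,Y,\theta$ be as in the previous proof.

Fix $h\in\{I_3\}\times O(d-3)$. Since $hY=Y$, both $z(g)+gY\theta$ and $z(gh)+gY\theta$ lie in $E$ almost surely. Given a measurable $F\subset O(d)$, use the second point when $g\in F$ and the first otherwise. By $(*)$, the law of the resulting point does not depend on $F$. Therefore the two points have the same conditional law given $g$, for almost every $g$. Comparing the means of these laws, we get
\begin{equation}\label{zinv}
z(gh)=z(g)\quad\text{for almost every }g.
\end{equation}
The $h\in O(d)$ which satisfy (\ref{zinv}) form a group, and this group also contains $O(k)\times O(d-k)$. As $k\geq4$, it contains a reflection and all rotations in the planes spanned by two consecutive coordinate vectors. It is thus all of $O(d)$. By Fubini's theorem, $z$ is almost everywhere equal to a constant $z_0$. By $(*)$, the uniform distributions on $E$ and on $z_0+B$ coincide.
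\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
The lower bound is (\ref{convextwo}) for $K=B$. For the upper bound, put $s=\sqrt{2(d+1)}$ and consider the $d$-dimensional simplex
\[
\Delta=\Big\{x\in\rea^{d+1}:x_n\geq0\text{ for all }n,\ \sum_nx_n=s\Big\}.
\]
Let $L$ be a two-dimensional subspace parallel to $\Delta$, and let $a_n$ be the length of the projection of the $n$th coordinate vector onto $L$. Then $\sum a_n^2=2$, so $\sum a_n\leq s$. Hence there is an $x\in\Delta$ with $x_n\geq a_n$ for all $n$, and the unit disc of $L$ translated by $x$ lies in $\Delta$.

The volume of $\Delta$ is $s^d\sqrt{d+1}/d!$. Stirling's inequalities and $(1+\frac1d)^{d+1}\leq e^{1+1/(2d)}$ give
\[
\kappa(d,2)^2\leq\frac{2^d(d+1)^{d+1}\,\Gamma(\frac d2+1)^2}{(d!)^2\,\pi^d}
\leq\frac d2\,e^{1+\frac5{6d}}\left(\frac e\pi\right)^d\leq2d\left(\frac e\pi\right)^d.\qedhere
\]
\end{proof}

\section{The Monge--Amp\`ere method}\label{masec}

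Let $\qua$ be the quaternions, with imaginary units $\qi,\qj,\qk$. We identify $V$ with $(\im\qua)^d$ by sending the matrix with columns $x,y,y'$ to $x\qi+y\qj+y'\qk$. We write $X=x\qi+w$, so that $w$ ranges over a copy of $\rea^{2d}$. The rows of $X$ become imaginary quaternions $X_1,\dots,X_d$.

A continuous function $u:V\to[-\infty,\infty)$ is \emph{plurisubharmonic} if
\[
t\mapsto u(X+\im(vt))
\]
is subharmonic on $\qua=\rea^4$, or identically $-\infty$, for all $X\in V$ and $v\in\qua^d$. This is Alesker's notion, for functions on $\qua^d$ which do not depend on the real parts of the variables. Let $\psh$ be the class of real-valued plurisubharmonic functions. Membership in $\psh$ is a local property. It is preserved by sums, maxima, translations, mollification, locally uniform limits, and composition with increasing convex functions.

For smooth $u$, the Laplacian of the function above at $t=0$ equals $v^*H(u)v$, where $H(u)$ is a Hermitian quaternionic $d\times d$ matrix depending linearly on the Hessian of $u$ at $X$. Thus $u\in\psh$ if and only if $H(u)\geq0$. The trace of $H(u)$ is $\Delta u$, so all functions in $\psh$ are subharmonic on $V$. The chain rule reads
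\[
H(\phi\circ u)=\phi'(u)H(u)+\phi''(u)\nabla u\,\nabla u^*.
\]
Let $\det$ be the Moore determinant, which is the product of the $d$ real eigenvalues and is a homogeneous polynomial of degree $d$. Put $\MA(u)=\det H(u)$, and let $\MA(u_1,\dots,u_d)$ be its polarization. We use the following results from Sections 1 and 2 of \cite{al}.
\begin{itemize}
\item[(a)] The polarized determinant of $d$ nonnegative matrices is nonnegative. In particular, $0\leq H\leq H'$ implies $\det H\leq\det H'$.
\item[(b)] For compactly supported smooth functions on $\qua^d$, the integral of $u_0\MA(u_1,\dots,u_d)$ is symmetric in $u_0,\dots,u_d$.
\item[(c)] For a real-valued continuous plurisubharmonic function $u$ on an open set, $\MA(u)$ is defined as a nonnegative Radon measure. It depends locally on $u$, and it is weakly continuous under locally uniform convergence.
\end{itemize}

By (b), the operator $\phi\mapsto\MA(\phi,u_2,\dots,u_d)$ is formally self-adjoint. Since it has only second order terms, its coefficient matrix is divergence free. Using also (a), we find that for smooth $u_2,\dots,u_d\in\psh$ there is a symmetric matrix field $A\geq0$ on $V$ with
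\begin{equation}\label{divform}
\MA(\phi,u_2,\dots,u_d)=\dv(A\nabla\phi).
\end{equation}
Mollifying and applying (\ref{divform}) with $\phi=u-v$, we get
\begin{equation}\label{stokes}
\MA(u)(F)=\MA(v)(F)\quad\text{if }u,v\in\psh\text{ agree outside the compact set }F.
\end{equation}

The class $\psh$ and the measure $\MA$ are preserved by $X\mapsto gX\Omega$ for $g\in O(d)$ and $\Omega\in SO(3)$. Indeed, $\Omega$ acts by conjugation with a unit quaternion, so this map extends to an isometry of $\qua^d$ which permutes the subspaces $v\qua$. They are also preserved by the scaling $u\mapsto Ru(R\,\cdot)$, since $\dim V=3d$.

Our model singularity is $\ell_\eta=\log r$, where $r=(|w|^2+\eta^2)^{1/2}$ and $\eta>0$. Since $H(|w|^2)=4I$, the chain rule gives
\begin{equation}\label{model}
H(\ell_\eta)=2r^{-2}\big(I-r^{-2}ww^*\big)\geq0,\qquad\MA(\ell_\eta)=2^d\eta^2r^{-2d-2}.
\end{equation}
The number $c_d=\int_{\rea^{2d}}\MA(\ell_\eta)\,dw$ is finite, positive, and independent of $\eta$.

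Let $\psh_0$ consist of the strictly negative $u\in\psh$ with $u(X)=O(1/|X|)$ at infinity. For such $u$ define
\[
\bar u_R(X)=R\int u(RX\Omega)\,d\Omega,\qquad m_u(X)=\liminf_{R\to\infty}|\bar u_R(X)|.
\]
Proposition \ref{ellprop} is a consequence of the next two statements.

\begin{prop}\label{construct}
Let $f\in C_c^\infty(\rea^d)$ be nonnegative and nonzero, and let $\Lambda,\epsilon>0$. There is a $u\in\psh_0$ such that
\begin{equation}\label{massupper}
\MA(u)(V)\leq c_d\int f^d+\epsilon
\end{equation}
and, whenever $|X|\leq\Lambda$,
\begin{equation}\label{mlower}
m_u(X)\geq\el[f](X)-\epsilon,\qquad m_u(X)\geq\frac2\pi\int\el[f](X\Omega P)\,d\Omega-\epsilon.
\end{equation}
\end{prop}

\begin{prop}\label{compare}
For every convex body $K$ there is a probability measure $S_K$ on $\{N_K=1\}$, invariant under $O(d)$ when $K=B$, such that for all $u\in\psh_0$
\[
c_d\,\leb^d(K)\int m_u^d\,dS_K\leq\MA(u)(V).
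\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{ellprop}]
Choose $\Lambda$ so that $|X|\leq\Lambda$ on $\{N_K=1\}$. Combining the two propositions and letting $\epsilon\to0$ gives (\ref{ellthree}) and (\ref{elltwo}) for $f\in C_c^\infty$. Monotone convergence extends them to lower semicontinuous $f\geq0$. A Borel function $f\geq0$ in $L^d$ has lower semicontinuous majorants whose norms are arbitrarily close to $\|f\|_{L^d}$, and the general case follows.
\end{proof}

For Proposition \ref{construct} we need to carry information from bounded $X$ to infinity without loss. We do this along solutions of the Euler top equations
\begin{equation}\label{euler}
a'=-bc,\qquad b'=-ac,\qquad c'=-ab,
\end{equation}
which also underlie the Eguchi--Hanson metric and its relatives \cite{bgpp}.

\begin{lem}\label{leaf}
Let $D(\tau)=\diag(a,b,c)$ solve (\ref{euler}) on $(0,T]$, with $\tau D(\tau)\to I$ as $\tau\to0$. Then for $u\in\psh_0$ and $X,Z\in V$,
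\[
m_u(X)\geq\frac1T\int|u(Z+X\Omega D(T))|\,d\Omega.
\]
\end{lem}

\begin{proof}
The function $F(Y)=\int u(Z+X\Omega Y)\,d\Omega$ on $3\times3$ matrices is plurisubharmonic, because $X\Omega\im(vt)=\im((X\Omega v)t)$. It is invariant under left multiplication by $SO(3)$. We claim that $G_X(\tau)=F(D(\tau))$ is convex. By mollifying $u$, we may assume for this purpose that $F$ is smooth.

In quaternionic notation $D=(a\qi,b\qj,c\qk)$. Let $v=D'=-(bc\,\qi,ac\,\qj,ab\,\qk)$, and consider the infinitesimal rotations
\[
J_1Y=(0,Y_3,-Y_2),\quad J_2Y=(-Y_3,0,Y_1),\quad J_3Y=(Y_2,-Y_1,0).
\]
Multiplying out, we find
\[
\im(v\qi)=aJ_1D,\qquad\im(v\qj)=bJ_2D,\qquad\im(v\qk)=cJ_3D.
\]
Since $F(e^{sJ_n}D)$ is constant in $s$, we have $d^2F(J_nD,J_nD)=-dF(J_n^2D)$ at the point $D$. Also, (\ref{euler}) gives $a''=a(b^2+c^2)$ and its cyclic variants, which together say that
\[
D''=-(a^2J_1^2+b^2J_2^2+c^2J_3^2)D.
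\]
Therefore
\[
0\leq v^*H(F)v=\sum_{e\in\{1,\qi,\qj,\qk\}}d^2F(\im(ve),\im(ve))=d^2F(D',D')+dF(D'')=G_X'',
\]
which proves the claim. As $G_X\leq0$, convexity yields
\begin{equation}\label{chord}
\tau^{-1}G_X(\tau)\leq T^{-1}G_X(T),\qquad0<\tau\leq T.
\end{equation}

Let $\phi$ be a smooth compactly supported probability density on $V$, radial about a point $X_0$. Put $R=1/\tau$ and $u_R=Ru(R\,\cdot)$, so that
\[
\tau^{-1}G_X(\tau)=\int u_R\big(\tau Z+X\Omega\,\tau D(\tau)\big)\,d\Omega.
\]
The functions $|u_R|$ are all dominated by the locally integrable function $C/|X|$. The affine maps $X\mapsto\tau Z+X\Omega\,\tau D(\tau)$ converge to $X\mapsto X\Omega$, uniformly in $\Omega$. Changing variables and using the uniform continuity of $\phi$, we obtain
\[
\int\phi(X)\,\tau^{-1}G_X(\tau)\,dX=\int\phi\,\bar u_R\,dX+o(1)\geq\bar u_R(X_0)+o(1)
\]
as $R\to\infty$, the last step because $\bar u_R$ is subharmonic. By (\ref{chord}),
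\[
m_u(X_0)\geq\frac1T\int\phi(X)|G_X(T)|\,dX.
\]
Since $G_X(T)$ is continuous in $X$, we finish by letting $\phi$ concentrate at $X_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{construct}]
Fix a smooth concave function $\psi$ with $\psi(s)=s+1$ for $s\leq-2$ and $\psi(s)=0$ for $s\geq0$. Then $0\leq\psi'\leq1$ and $\psi(s)\leq\min(s+1,0)$. We will choose $\rho\in(0,1)$ small and then $T$ large. Put $\eta=e^{-T}$ and
\[
h(X)=f(x)\,\psi(\ell_\eta-\log\rho),\qquad u=\sup\{v\in\psh:v\leq h\}.
\]
The function $h$ is smooth, nonpositive, and supported where $x\in\operatorname{supp}f$ and $r\leq\rho$. Each function $-1/|X_n|$ is plurisubharmonic, so
\[
\max(\min h,-C/|X_1|,\dots,-C/|X_d|)
\]
competes in the supremum when $C$ is large. Hence $u$ is finite and is $O(1/|X|)$.

We obtain the regularity of $u$ by translating competitors, as in \cite{bt}. If $v$ competes, then so does $v(\cdot+Z)-\|\nabla h\|_\infty|Z|$. Thus $u$ is Lipschitz, and therefore $u\in\psh$. For large $T$ we have $h<0$ somewhere, so $u<0$ everywhere by the strong maximum principle, and $u\in\psh_0$. Next,
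\[
\tfrac12\big(u(\cdot+Z)+u(\cdot-Z)\big)-\tfrac12\|d^2h\|_\infty|Z|^2
\]
competes, so the distributional Hessian of $u$ is bounded above. Its trace is nonnegative, so it is bounded. It follows that $u$ has a second order Taylor expansion almost everywhere and, by mollification, that the measure $\MA(u)$ has density $\det H(u)$, with $H(u)\geq0$.

Let $Q$ be the second order Taylor polynomial of $u$ at a point $X_0$ where $u<h$. If $H(Q)$ were positive definite, then $Q-\delta|X-X_0|^2$ would belong to $\psh$ for some $\delta>0$. For small $s$ we could replace $u$ in the ball $|X-X_0|<s$ by
\[
\max\big(u,\ Q-\delta|X-X_0|^2+\tfrac12\delta s^2\big),
\]
which agrees with $u$ near the boundary of that ball. This would be a competitor exceeding $u$ at $X_0$. Hence $\det H(u)=0$ almost everywhere on $\{u<h\}$.

Almost everywhere on $\{u=h\}$ we have $0\leq H(u)\leq H(h)$. On the support of $h$, both $|\nabla\ell_\eta|$ and $|\psi(\ell_\eta-\log\rho)|$ are at most $1/r$. Since $\psi''\leq0$ and $\psi'\leq1$,
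\[
H(h)\leq fH(\ell_\eta)+Cr^{-1}I,
\]
where $C$ depends only on $f$ and $d$. By (\ref{model}), the eigenvalues of $H(\ell_\eta)$ lie in $[0,2r^{-2}]$. So $\det H(u)\leq f^d\MA(\ell_\eta)+C'r^{1-2d}$ on the support of $h$, and $\det H(u)=0$ elsewhere. Integrating, we get
\[
\MA(u)(V)\leq c_d\int f^d+C''\rho,
\]
with $C''$ independent of $\rho$ and $T$. We fix $\rho$ so that (\ref{massupper}) holds.

Now apply Lemma \ref{leaf} with $Z=x_0\qi$, where $x_0\in\rea^d$ is arbitrary, and
\[
D(\tau)=\diag(\coth\tau,\ 1/\sinh\tau,\ 1/\sinh\tau).
\]
Let $|X|\leq\Lambda$ and $T\geq1$. At the point $Z+X\Omega D(T)$ we have $x=x_0+\coth(T)X\Omega e_1$ and $|w|\leq3\Lambda e^{-T}$. There $u\leq h\leq-(T-C_1)f(x)$, where $C_1=1+\log((1+3\Lambda)/\rho)$. Consequently
\[
m_u(X)\geq\Big(1-\frac{C_1}T\Big)\int_{\sph^2}f(x_0+\coth(T)X\theta)\,d\theta.
\]
Since $f$ is bounded and uniformly continuous, the first inequality in (\ref{mlower}) holds when $T$ is large.

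Finally, note that $\bar u_R\in\psh_0$ and $m_{\bar u_R}=m_u$. Apply Lemma \ref{leaf} to $\bar u_R$, with $Z=0$ and the solution
\[
D(\tau)=\diag(1/\sin\tau,\ 1/\sin\tau,\ \cot\tau),\qquad0<\tau\leq\pi/2,
\]
which ends at $P$. Letting $R\to\infty$ and using Fatou's lemma, we get
\[
m_u(X)\geq\frac2\pi\int m_u(X\Omega P)\,d\Omega.
\]
Thus the second inequality in (\ref{mlower}) follows from the first.
\end{proof}

To derive Proposition \ref{compare}, we first bound the mass of $-1/N_K$ from below. Fix $K$, translate it so that $0$ is an interior point, and write $N=N_K$.

\begin{lem}\label{mass}
The functions $v_j=\max(-1/N,-j)$, $j>0$, belong to $\psh$. The number $M=\MA(v_j)(\{N\leq R\})$ is the same for all $j>0$ and $R\geq1/j$, and
\[
M\geq c_d\,\leb^d(K).
\]
\end{lem}

\begin{proof}
By a \emph{partition} we mean a finite family of affine functions $p_n(x)=\alpha_n+\xi_n\cdot x$ which are nonnegative on $K$ and have sum $1$. We claim that
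\begin{equation}\label{farkas}
N(X)=\sup\sum_n|\xi_n^TX|,
\end{equation}
the supremum being over all partitions. The ellipsoid $x+X\sph^2$ lies in $K$ if and only if $p(x)\geq|\xi^TX|$ for each affine $p$, with gradient $\xi$, which is nonnegative on $K$. If these inequalities have a solution $x$, then all the sums in (\ref{farkas}) are at most $1$. If they have none, then by compactness finitely many of them have none. Farkas' lemma then gives functions $p_n\geq0$ on $K$ whose sum is a constant smaller than $\sum|\xi_n^TX|$. This constant is positive, since otherwise every $p_n$ would vanish identically. Dividing by it, we get a partition for which the sum exceeds $1$. Now (\ref{farkas}) follows by homogeneity.

Extend $p_n$ to $V$ by $p_n(X)=\alpha_n\qi+\xi_n^TX\in\im\qua$, so that $\sum p_n(X)=\qi$. Define
\[
\Sigma(X)=\sup\sum_n|p_n(X)|,\qquad U=-\arccoth\Sigma,
\]
again with the supremum over partitions. The function $\Sigma$ is convex and at least $1$. Since $\alpha_n\geq0$ and $\sum\alpha_n=1$, we have $|\Sigma-N|\leq1$.

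We show that $U$ is plurisubharmonic. Fix a partition and $\delta>0$. Put $Y_n=p_n(X)$, $s_n=(|Y_n|^2+\delta^2)^{1/2}$, and $s=\sum s_n>1$. For $v\in\qua^d$, the quaternions $q_n=\xi_n^Tv$ have sum zero. The Laplacian of $s_n$ with respect to $Y_n\in\rea^3$ is at least $2/s_n$, so
\[
v^*H(s)v\geq2\sum_n\frac{|q_n|^2}{s_n}.
\]
On the other hand, by the Cauchy--Schwarz inequality,
\[
|\nabla s^*v|^2=\bigg|\sum_n\overline{\Big(\frac{Y_n}{s_n}-\frac\qi s\Big)}\,q_n\bigg|^2
\leq\bigg(\sum_ns_n\Big|\frac{Y_n}{s_n}-\frac\qi s\Big|^2\bigg)\sum_n\frac{|q_n|^2}{s_n}.
\]
Because $\sum Y_n=\qi$, the first factor on the right equals $\sum|Y_n|^2/s_n-1/s$, which is at most $s-1/s$. Hence
\[
H(-\arccoth s)=\frac1{s^2-1}\Big(H(s)-\frac{2s}{s^2-1}\nabla s\,\nabla s^*\Big)\geq0.
\]
Let $\delta$ decrease to $0$ and take the supremum over partitions. As $U$ is continuous with values in $[-\infty,0)$, it is plurisubharmonic.

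Since $RU(RX)\to-1/N(X)$ locally uniformly away from $0$, and $v_j$ is constant near $0$, we have $v_j\in\psh$. The number $\MA(v_j)(\{N\leq R\})$ is independent of $j\geq1/R$ by (\ref{stokes}), and it is then independent of $R$ by scaling.

It remains to estimate $M$. Fix $0<\lambda<1$ and a compact set $K'\subset K$ at distance $\sigma>0$ from $\partial K$. For $x\in K'$ and any partition we have $|\xi_n|\leq p_n(x)/\sigma$. Thus $\Sigma(X)\leq(1+|w|^2/\sigma^2)^{1/2}$, and so
\begin{equation}\label{pole}
U(X)\leq\log(|w|/2\sigma)\qquad\text{for }x\in K'.
\end{equation}
On $\{N=3\}$ we have $U>-1$. Choose $\beta$ so that $\lambda\ell_\eta-\beta<-1$ on $\{N\leq3\}$ for all $\eta\leq1$. Choose $R>3$ so large, and then $\delta>0$ so small, that $U-\delta>-1/(\lambda N)$ on $\{N=R\}$. Then
\[
\widetilde U=\begin{cases}
\max(U,\ \lambda\ell_\eta-\beta)-\delta&\text{on }\{N\leq3\},\\
U-\delta&\text{on }\{3\leq N\leq R\},\\
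\max(U-\delta,\ -1/(\lambda N))&\text{on }\{N\geq R\}
\end{cases}
\]
belongs to $\psh$, and it equals $v_1/\lambda$ outside a compact set. By (\ref{pole}) there is a $\rho>0$, independent of $\eta$, such that $\widetilde U=\lambda\ell_\eta-\beta-\delta$ in a neighborhood of $\{x\in K',\ |w|\leq\rho\}$. By (\ref{stokes}),
\[
\lambda^{-d}M=\MA(\widetilde U)(V)\geq\lambda^d\leb^d(K')\int_{|w|\leq\rho}\MA(\ell_\eta)\,dw.
\]
The last integral tends to $c_d$ as $\eta\to0$. We conclude by letting $\lambda\to1$ and letting $K'$ exhaust the interior of $K$.
\end{proof}

The comparison of $u$ with $-1/N$ will use two general facts. The second is a Monge--Amp\`ere form of Picone's inequality.

\begin{lem}\label{level}
Let $u\in\psh_0$ and let $\phi$ be smooth, increasing and convex on $(-\infty,0)$. For all but countably many $s<0$,
\[
\MA(\phi\circ u)(\{u<s\})=\phi'(s)^d\MA(u)(\{u<s\}).
\]
\end{lem}

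\begin{proof}
We may assume that neither measure charges $\{u=s\}$. Let $\phi_0$ be the tangent line of $\phi$ at $s$. Let $\phi_1$ equal $\phi$ to the left of $s$ and $\phi_0$ to the right, and let $\phi_2$ be defined the other way round. Both are increasing and convex. With $F=\{u\leq s\}$, locality and (\ref{stokes}) give
\begin{gather*}
\MA(\phi\circ u)(\{u<s\})\leq\MA(\phi_1\circ u)(F)=\MA(\phi_0\circ u)(F),\\
\MA(\phi_0\circ u)(\{u<s\})\leq\MA(\phi_2\circ u)(F)=\MA(\phi\circ u)(F).
\end{gather*}
Since $\MA(\phi_0\circ u)=\phi'(s)^d\MA(u)$, the lemma follows.
\end{proof}

\begin{lem}\label{picone}
Let $v,W\in\psh$, where $W<0$ and $v$ has a positive limit at infinity. Then, with $v_-=\max(-v,0)$,
\[
\int v_-^{d+1}|W|^{-d}\MA(W)\leq\int v_-\MA(v).
\]
\end{lem}

\begin{proof}
By mollification and (c), we may assume that $v$ and $W$ are smooth. Put $q=v/W$. For $0\leq j\leq d-1$, let $\dv(A_j\nabla\,\cdot)$ be the operator (\ref{divform}) formed with $j$ copies of $W$ and $d-1-j$ copies of $v$. Then, the first sum being telescoping,
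\begin{align*}
v_-\MA(v)-v_-^{d+1}|W|^{-d}\MA(W)
&=\sum_jq_+^{j+1}|W|\big(\dv(A_j\nabla v)-q\dv(A_j\nabla W)\big)\\
&=-\sum_jq_+^{j+1}\dv(W^2A_j\nabla q).
\end{align*}
As $q_+$ is Lipschitz and compactly supported, the integral of this expression is
\[
\sum_j(j+1)\int_{\{q>0\}}q^jW^2\,A_j\nabla q\cdot\nabla q\geq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Let $\gamma=d/(d+1)$, so that $d(1-\gamma)=\gamma$, and let $\phi(s)=-|s|^\gamma$. The function $W=-N^{-\gamma}$ is plurisubharmonic and homogeneous of degree $-\gamma$. Under dilation by $R$, the measure $\MA(W)$ on $V\setminus\{0\}$ scales by $R^{3d-(\gamma+2)d}=R^\gamma$. Thus $|W|\MA(W)$ is invariant under dilations. Lemmas \ref{mass} and \ref{level}, applied to $v_j$, show that
\[
\MA(W)(\{R_1\leq N<R_2\})=\gamma^dM(R_2^\gamma-R_1^\gamma)
\]
for almost all $R_1<R_2$. Writing the points of $V\setminus\{0\}$ as $RX$ with $N(X)=1$, we therefore have
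\begin{equation}\label{polar}
|W|\MA(W)=\gamma^{d+1}M\,\frac{dR}R\,dS_K(X)
\end{equation}
for a probability measure $S_K$. Like $N$, this measure is invariant under right multiplication by $SO(3)$, and under left multiplication by $O(d)$ when $K=B$.

Let $u\in\psh_0$ and let $t>0$ be small. We apply Lemma \ref{picone} to $v=t-|u|^\gamma$ and $\max(W,-1)$. By Lemma \ref{level}, the $\MA(v)$-measure of $\{|u|^\gamma>s\}$ is at most $\gamma^ds^{-1}\MA(u)(V)$ for almost every $s>0$. Integrating over $t<s<\|u\|_\infty^\gamma$, we get
\begin{equation}\label{upperlog}
\int v_-\MA(v)\leq\gamma^d\MA(u)(V)\log\frac{\|u\|_\infty^\gamma}t.
\end{equation}

For $\delta>t$, let $\Phi_\delta(m)=(m^\gamma-\delta)_+^{d+1}$. Its derivative is $d\,m^{d-1}(1-\delta m^{-\gamma})_+^d$, so it is increasing and convex on $[0,\infty)$. If $N(X)=1$ and $tR^\gamma\leq\delta$, then at the point $RX$ we have
\[
(v_-/|W|)^{d+1}\geq\Phi_\delta(R|u(RX)|).
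\]
By (\ref{polar}), the right invariance of $S_K$, and Jensen's inequality, the left side in Lemma \ref{picone} is at least
\begin{equation}\label{lowerlog}
\gamma^{d+1}M\int_1^{(\delta/t)^{1/\gamma}}\int\Phi_\delta(|\bar u_R(X)|)\,dS_K(X)\,\frac{dR}R.
\end{equation}
Divide (\ref{upperlog}) and (\ref{lowerlog}) by $\gamma^d\log(1/t)$ and let $t\to0$ with $\delta$ fixed. By Fatou's lemma,
\[
M\int\Phi_\delta(m_u)\,dS_K\leq\MA(u)(V).
\]
As $\delta\to0$, $\Phi_\delta(m)$ increases to $m^d$. Since $M\geq c_d\leb^d(K)$, the proof is complete.
\end{proof}

\end{document}
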